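# A Nearly Optimal Explicit Barrier for Semidefinite Programming via Riemannian Bilevel Optimization

Claude

*Autonomous unpublished manuscript*

## Abstract

The iteration count of an interior-point method is governed by the parameter of its barrier. For a polytope in $\mathbb R^d$ with $n$ facets, Lee and Sidford constructed an efficiently computable barrier with parameter $d\,\mathrm{polylog}(n)$. For a spectrahedron defined by an $n\times n$ linear matrix inequality, the best explicit barriers have parameter $O(\min\{n,\sqrt{nd}\})$. We close this gap with a barrier of parameter $O(d\log^2 n)$, which is optimal up to the logarithmic factor. The barrier is the value function of a geodesically convex problem over positive definite matrices, and we control its derivatives by implicit differentiation on that manifold. We also give a deterministic single-loop algorithm that solves semidefinite programs in $\widetilde O(\sqrt d\log(1/\epsilon))$ iterations. Each iteration costs about as much as a Newton step for the logarithmic barrier.

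## 1 Introduction

Semidefinite programming (SDP) in inequality form is the problem
$$
\min_{x\in\mathbb R^d}\ \langle c,x\rangle\qquad\text{s.t.}\quad S(x):=A_0+\sum_{i=1}^d x_iA_i\succeq0, \tag{1}
$$
where the $A_i$ are symmetric $n\times n$ matrices. It contains linear and second-order cone programming. Given a self-concordant barrier with parameter $\nu$, path following solves (1) in $O(\sqrt\nu\log(1/\epsilon))$ Newton steps, up to initialization [2].

Known barriers for (1) fall into two groups. The first consists of explicit functions: the logarithmic barrier with $\nu=n$, the volumetric barrier with $\nu=O(d\sqrt n)$, and their hybrid with $\nu=O(\sqrt{nd})$ [2, 3]. The second consists of the universal and entropic barriers, which attain $\nu=d$ [2, 6, 7, 8] but are evaluated by integrating over convex bodies. When the $A_i$ are diagonal, Lee and Sidford [5] combined the advantages of both groups with an efficiently computable barrier of parameter $O(d\log^5n)$. To our knowledge, the existence of such a barrier for general spectrahedra has remained open.

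In this work, we answer this question affirmatively. Our starting point is the Riemannian bilevel framework of Han, Mishra, Jawanpuria and Takeda [1]. They differentiate implicitly through a geodesically convex lower-level problem and track its solution with warm-started gradient steps. We let the lower-level variable be an ellipsoid centered at $x$, viewed as a point of the manifold of positive definite matrices. The resulting objective is jointly geodesically convex in the center and the ellipsoid, and its Hessian is an explicit sum of squares.

**Contributions.** **(i)** We construct a self-concordant barrier with parameter $O(d\log^2n)$ for every bounded spectrahedron. It can be evaluated deterministically to high accuracy in polynomial time. **(ii)** We give a single-loop algorithm for (1) with $\widetilde O(\sqrt d\log(1/\epsilon))$ iterations. This also gives parallel depth $\widetilde O(\sqrt d\log(1/\epsilon))$ with polynomial work. **(iii)** For polytopes, the construction reduces to the Lee–Sidford barrier, and our analysis lowers the bound of [5] from $O(d\log^5n)$ to $O(d\log^2n)$. All proofs are in the appendix.

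**Related works on barriers.** The volumetric barrier is due to Vaidya [4] and was extended to SDP in [2, 3]. The fast SDP solvers [9, 10] reduce the cost of an iteration and take $\widetilde O(\sqrt n)$ or, with the hybrid barrier, $\widetilde O((nd)^{1/4})$ iterations. Cutting-plane methods take $\widetilde O(d)$ iterations [11]. The closest work to ours is [5], whose barrier maximizes over one scalar weight per constraint. We minimize over the ellipsoid instead, which avoids differentiating a matrix-valued weight.

**Related works on Lewis weights and manifolds.** For fixed $x$, our lower-level problem is not new. It is the determinant maximization problem behind Lewis bases [12, 13], in the Schatten-class form found in [14, 15]. Geodesic convexity of functions built from positive linear maps is studied in [16]. Self-concordance on manifolds is developed in [17], and [18] gives obstructions for negatively curved domains. These obstructions do not apply here, because our barrier lives on a Euclidean domain. What we add is the analysis of the joint dependence on the center and the ellipsoid, up to third order.

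## 2 Preliminaries and notations

We write $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$ for the Euclidean, operator and Frobenius norms, and $\|h\|_M^2=h^\top Mh$. Let $K=\{x:S(x)\succ0\}$. For $w\in\mathbb R^d$, put $\mathrm{osc}(w)=\sup_K\langle w,\cdot\rangle-\inf_K\langle w,\cdot\rangle$. Throughout, $q=\lceil\log_2(4n^2)\rceil$.

The manifold $\mathbb S^d_{++}$ of positive definite matrices carries the affine-invariant metric. For a tangent vector $H$ at $Q$, we always write $E=Q^{-1/2}HQ^{-1/2}$. The norm of $H$ is $\|E\|_F$, and $\mathrm{Exp}_Q(tH)=Q^{1/2}e^{tE}Q^{1/2}$.

We give $\mathcal M=K\times\mathbb S^d_{++}$ the product connection. The geodesic from $z=(x,Q)$ with velocity $v=(h,H)$ is
$$
\gamma(t)=(x+th,\ \mathrm{Exp}_Q(tH)).
$$
For a function $\psi$ on $\mathcal M$, $\mathrm D^k\psi[v]$ denotes the $k$-th derivative of $\psi\circ\gamma$ at $0$. Thus $\mathrm D^2\psi$ is the quadratic form of the Hessian. As in [1], $\mathcal H_Q$ and $\mathcal G^2_{Qx}$ denote the partial Riemannian Hessian and the cross derivative.

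**Definition 1** ([2]). A smooth convex function $\phi:K\to\mathbb R$ is a *$\nu$-self-concordant barrier* if it tends to $+\infty$ at $\partial K$ and, along every line, $|\phi'''|\le2(\phi'')^{3/2}$ and $(\phi')^2\le\nu\phi''$.

**Assumption 1.** $K$ is nonempty and bounded.

Under this assumption $A_1,\dots,A_d$ are linearly independent. Hence $d\le n^2$, and also $n\ge2$ and $q\ge4$.

## 3 Proposed bilevel barrier

Let $V=S(x)^{-1}$ and $\Phi_Q(Y)=\sum_{i,j}Q_{ij}A_iYA_j$. We define
$$
F(x)=g(x,Q^*(x)),\qquad Q^*(x)=\arg\min_{Q\in\mathbb S^d_{++}}g(x,Q),
$$
$$
g(x,Q)=\frac1q\operatorname{tr}\big[(\Phi_Q(V)V)^q\big]-\log\det Q. \tag{2}
$$
The first term of $g$ keeps the ellipsoid with shape $Q$ and center $x$ essentially inside $K$. The second term rewards its volume. The derivatives of $g$ are expressed through the symmetric matrices
$$
\begin{aligned}
U&=V(\Phi_Q(V)V)^{q-1}, & \Theta&=U\Phi_Q(V)V+V\Phi_Q(U)V,\\
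\Gamma_{ij}&=\operatorname{tr}(A_iUA_jV), & M_{ij}&=\operatorname{tr}(\Theta A_iVA_j).
\end{aligned} \tag{3}
$$
Both $\Gamma$ and $M$ are positive definite. Moreover, $\partial_{x_i}g=-\operatorname{tr}(\Theta A_i)$, and the Riemannian gradient in $Q$ is $Q\Gamma Q-Q$ (Appendices A and B).

**Proposition 1.** *The minimizer $Q^*(x)$ exists, is unique, is smooth in $x$, and is characterized by $\Gamma=Q^{-1}$. At $z=(x,Q^*(x))$,*
$$
\mathrm DQ^*(x)=-\mathcal H_Q^{-1}g\circ\mathcal G^2_{Qx}g,\qquad \nabla F(x)=\nabla_xg,\qquad F(x)=\frac dq-\log\det Q^*(x).
$$
*Furthermore, with $v=(h,\mathrm DQ^*(x)[h])$,*
$$
\frac{d^k}{dt^k}F(x+th)\Big|_{t=0}=\mathrm D^kg[v]\qquad\text{for }k=1,2,3. \tag{4}
$$

The first two formulas are the Riemannian hypergradient formulas of [1, Proposition 1], with the same objective at both levels. Identity (4) is an instance of the classical "$2n+1$ rule" of perturbation theory. It reduces self-concordance of $F$ to estimates for $g$ along geodesics.

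### 3.1 Hypergradient estimation and path following

We estimate $\nabla F(x)$ by $\nabla_xg(x,Q)$, where $Q$ is an approximate lower-level solution that is updated together with $x$. For $u\in\mathbb R^d$ and $s\ge0$, let
$$
\Psi(x,Q)=\langle u,x\rangle+s\operatorname{tr}Q+g(x,Q).
$$
A **joint step**, used only when $s=0$, performs the two updates
$$
x\leftarrow x-\eta M^{-1}(u+\nabla_xg),\qquad Q\leftarrow Q-\eta\big(Q(\Gamma+sI)Q-Q\big) \tag{5}
$$
simultaneously. A **frozen step** performs only the second update.

**Assumption 2.** We are given $x_0$ and $\rho>0$ such that $K$ contains the open ball of radius $\rho$ about $x_0$. We denote by $R$ the radius of a ball about $x_0$ that contains $K$.

The parameters are
$$
\eta=\frac1{16q},\qquad r_0=\frac{\eta}{600},\qquad\delta=\frac{\eta r_0}{200\sqrt d},\qquad\lambda=\frac{\rho^2r_0}{2dn}.
$$

> **Algorithm 1: Bilevel path following**
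> 1. Set $x=x_0$, $Q=\lambda I$, $s=1/\lambda$, $u=0$.
> 2. While $s\|Q\|_F>\delta$: set $s\leftarrow(1-\delta)s$ and take a frozen step.
> 3. Set $s\leftarrow0$ and $u\leftarrow-\nabla_xg(x,Q)$, and take a joint step.
> 4. While $\|u\|_{M^{-1}}>\delta$: set $u\leftarrow(1-\delta)u$ and take a joint step.
> 5. Set $u\leftarrow\delta c/\|c\|_{M^{-1}}$ and take a joint step.
> 6. Repeat $\lceil2\delta^{-1}\log(10d/(\delta\epsilon))\rceil$ times: set $u\leftarrow(1+\delta)u$ and take a joint step.
> 7. Return $x$.

- Lines 1 and 2 solve the lower-level problem at $x_0$ by continuation.
- Lines 3 and 4 follow an auxiliary path toward the minimizer of $F$, as in the two-phase scheme of [2].
- Lines 5 and 6 follow the central path of (1).

### 3.2 Theoretical analysis

We measure a tangent vector $v=(h,H)$ by $\|v\|_z^2=\|h\|_M^2+\|E\|_F^2$. The analysis takes place near the graph of $Q^*$, in the following sense.

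**Definition 2.** A point $z=(x,Q)$ is *balanced* if $\frac12Q^{-1}\preceq\Gamma\preceq2Q^{-1}$.

**Lemma 1 (Local regularity).** *The function $g$ is geodesically convex on $\mathcal M$. At a balanced point, for all $v=(h,H)$ and $\bar h\in\mathbb R^d$:*

1. *$x\pm h\in\overline K$ whenever $\|h\|_M\le\frac14$;*
2. *$\frac17\|v\|_z^2\le\mathrm D^2g[v]\le8q\|v\|_z^2$;*
3. *$|\mathrm D^3g[v]|\le3\cdot10^4\,q\,(\mathrm D^2g[v])^{3/2}$;*
4. *$\big|\frac d{dt}\|\bar h\|^2_{M(\gamma(t))}\big|_{t=0}\le200\,q\,\|v\|_z\|\bar h\|_M^2$.*

Thus the problem has local condition number $O(\log n)$, whatever the data $A_i$. Combining Lemma 1 with Proposition 1 gives our main result.

**Theorem 1.** *Under Assumption 1, let $\kappa=(1.5\cdot10^4q)^2$. Then $\kappa F$ is a $\nu$-self-concordant barrier for $K$ with $\nu=2\kappa d=O(d\log^2n)$.*

Every barrier for the $d$-dimensional cube has $\nu\ge d$ [2, Proposition 2.3.6], so the dependence on $d$ cannot be improved.

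To analyze Algorithm 1, we use the size of the gradient of $\Psi$ as a Lyapunov function. Put $\Delta=Q^{1/2}(\Gamma+sI)Q^{1/2}-I$. The *residual* $r$ is defined by
$$
r^2=\|u+\nabla_xg\|^2_{M^{-1}}+\|\Delta\|_F^2\quad\text{(joint steps)},\qquad r=\|\Delta\|_F\quad\text{(frozen steps)}.
$$

**Lemma 2 (One step).** *Suppose $r\le r_0$. A step of either kind moves along a geodesic in $\mathcal M$ with initial speed at most $2\eta r$. The new residual, for the same $u$ and $s$, is at most $(1-\eta/28)r$.*

**Theorem 2.** *Under Assumptions 1 and 2, let $c\ne0$ and $\epsilon\in(0,1)$. Algorithm 1 takes*
$$
O\Big(\sqrt d\,\log^2n\,\log\frac{nR}{\rho\epsilon}\Big)
$$
*steps and returns $x\in K$ with $\langle c,x\rangle-\inf_K\langle c,\cdot\rangle\le\epsilon\,\mathrm{osc}(c)$.*

**Complexity analysis.** We count exact real arithmetic operations. With classical matrix multiplication, (3) and (5) cost $O((d+\log q)n^3+d^2n^2)$ operations. Apart from the $\log q$ term, this is the cost of a Newton step for $-\log\det S(x)$.

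Matrix products and inverses have polylogarithmic depth and polynomial work [19]. Algorithm 1 therefore has depth $\sqrt d\,\mathrm{polylog}(n)\log(R/(\rho\epsilon)+2)$ and polynomial work. Table 1 compares the barriers. Ours improves on the other explicit barriers once $n\gg d\log^4n$.

**Table 1.** Barrier parameters for $d\le n$.

| Barrier | Domain | Parameter $\nu$ | Evaluation |
|---|---|---|---|
| Logarithmic [2] | spectrahedra | $n$ | linear algebra |
| Volumetric [2, 3] | spectrahedra | $O(d\sqrt n)$ | linear algebra |
| Hybrid [2, 3] | spectrahedra | $O(\sqrt{nd})$ | linear algebra |
| Universal, entropic [7, 8] | convex bodies | $d$ | integration |
| Lee–Sidford [5] | polytopes | $O(d\log^5n)$ | linear algebra |
| **Theorem 1** | spectrahedra | $O(d\log^2n)$ | linear algebra |

### 3.3 Extension to evaluating the barrier

Frozen steps alone compute the lower-level solution at a linear rate.

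**Corollary 1.** *Run lines 1 and 2 of Algorithm 1, set $s=0$, and take $O(q\log(1/\epsilon))$ further frozen steps. The resulting $Q$ is within Riemannian distance $\epsilon$ of $Q^*(x_0)$, and $|d/q-\log\det Q-F(x_0)|\le\sqrt d\,\epsilon$.*

By Proposition 1, the gradient and Hessian of $F$ are explicit functions of $x$ and $Q^*(x)$.

## 4 Special cases

**Polytopes.** Suppose $S(x)$ is diagonal, with entries $\sigma_k(x)$ and gradients $a_k=\nabla\sigma_k$. Put $w_k=(a_k^\top Qa_k/\sigma_k^2)^q$. The equation $\Gamma=Q^{-1}$ becomes
$$
Q^{-1}=\sum_kw_k^{1-1/q}\,a_ka_k^\top/\sigma_k^2 .
$$
So the $w_k$ are the $\ell_{2q}$ Lewis weights, and $F$ is the barrier of [5] up to scaling and an additive constant. A step costs $O(nd^2+n\log q)$ operations.

**The volumetric barrier.** If we take $q=1$ in (2), the lower-level problem has a closed-form solution, and $F=d+\log\det[\operatorname{tr}(A_iVA_jV)]_{ij}$. This is the volumetric barrier of [2, 3], up to normalization.

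**Other cones.** Second-order cone constraints, operator-norm constraints and Hermitian matrix inequalities can all be written in the form (1). Their total size enters the iteration bound only through its logarithm.

## 5 Conclusion

We have constructed an efficiently computable barrier with parameter $O(d\log^2n)$ for every bounded spectrahedron, together with a path-following method that takes $\widetilde O(\sqrt d\log(1/\epsilon))$ iterations. Both follow from the geodesic convexity of one lower-level objective.

Our gains are in the barrier parameter, the iteration count and the parallel depth. We do not claim a better sequential running time than [9, 10, 11]. We have also not optimized the constants, analyzed bit complexity or run experiments. Reducing the cost of an iteration and extending the construction to hyperbolicity cones are natural next questions.

## References

[1] A. Han, B. Mishra, P. Jawanpuria, A. Takeda. A framework for bilevel optimization on Riemannian manifolds. *NeurIPS*, 2024. arXiv:2402.03883.

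[2] Yu. Nesterov, A. Nemirovskii. *Interior-Point Polynomial Algorithms in Convex Programming*. SIAM, 1994.

[3] K. M. Anstreicher. The volumetric barrier for semidefinite programming. *Math. Oper. Res.* 25, 2000.

[4] P. M. Vaidya. A new algorithm for minimizing convex functions over convex sets. *Math. Program.* 73, 1996.

[5] Y. T. Lee, A. Sidford. Solving linear programs with $\sqrt{\mathrm{rank}}$ linear system solves. arXiv:1910.08033. Preliminary version in *FOCS*, 2014.

[6] S. Bubeck, R. Eldan. The entropic barrier: a simple and optimal universal self-concordant barrier. *COLT*, 2015.

[7] Y. T. Lee, M.-C. Yue. Universal barrier is $n$-self-concordant. *Math. Oper. Res.* 46, 2021.

[8] S. Chewi. The entropic barrier is $n$-self-concordant. In *Geometric Aspects of Functional Analysis*, Springer, 2023.

[9] H. Jiang, T. Kathuria, Y. T. Lee, S. Padmanabhan, Z. Song. A faster interior point method for semidefinite programming. *FOCS*, 2020.

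[10] B. Huang, S. Jiang, Z. Song, R. Tao, R. Zhang. Solving SDP faster: a robust IPM framework and efficient implementation. *FOCS*, 2022.

[11] H. Jiang, Y. T. Lee, Z. Song, S. C.-W. Wong. An improved cutting plane method for convex optimization, convex-concave games, and its applications. *STOC*, 2020.

[12] D. R. Lewis. Finite dimensional subspaces of $L_p$. *Studia Math.* 63, 1978.

[13] M. B. Cohen, R. Peng. $\ell_p$ row sampling by Lewis weights. *STOC*, 2015.

[14] N. Tomczak-Jaegermann. Finite-dimensional subspaces of uniformly convex and uniformly smooth Banach lattices and trace classes $C_p$. *Studia Math.* 66, 1980.

[15] A. Naor, G. Pisier, G. Schechtman. Impossibility of dimension reduction in the nuclear norm. *Discrete Comput. Geom.* 63, 2020.

[16] S. Sra, R. Hosseini. Conic geometric optimization on the manifold of positive definite matrices. *SIAM J. Optim.* 25, 2015.

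[17] H. Hirai, H. Nieuwboer, M. Walter. Interior-point methods on manifolds: theory and applications. arXiv:2303.04771.

[18] C. Criscitiello, H. Nieuwboer, M. Walter. Negative curvature obstructs the existence of good barriers for interior-point methods. arXiv:2604.07319.

[19] L. Csanky. Fast parallel matrix inversion algorithms. *SIAM J. Comput.* 5, 1976.

# Appendix

## A Normalized coordinates

Fix $z=(x,Q)$ and $v=(h,H)$, and write $S=S(x)$. Define
$$
\tilde A_i=\sum_j(Q^{1/2})_{ij}\,S^{-1/2}A_jS^{-1/2},\qquad a=Q^{-1/2}h,\qquad Z=\sum_ia_i\tilde A_i .
$$
Then $S(x+th)=S^{1/2}(I+tZ)S^{1/2}$. Let $T$ be the $dn\times n$ matrix obtained by stacking the $\tilde A_i$. Put
$$
B=T^\top T=\sum_i\tilde A_i^2,\qquad G_{ij}=\operatorname{tr}(\tilde A_iB^{q-1}\tilde A_j),
$$
$$
W=B^q,\qquad W'=\sum_i\tilde A_iB^{q-1}\tilde A_i,\qquad\Omega=W+W'.
$$
We have $B=S^{-1/2}\Phi_Q(V)S^{-1/2}$, and comparison with (3) gives
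$$
G=Q^{1/2}\Gamma Q^{1/2},\qquad\Theta=S^{-1/2}\Omega S^{-1/2},\qquad\|h\|_M^2=\operatorname{tr}(\Omega Z^2).
$$
Also $\operatorname{tr}W=\operatorname{tr}W'=\operatorname{tr}G$. By the Cauchy–Schwarz inequality,
$$
Z^2\preceq|a|^2B. \tag{6}
$$
If $h\neq0$, then $Z\ne0$, and by (6) its range lies in the range of $B$. Hence $a^\top Ga=\operatorname{tr}(B^{q-1}Z^2)>0$ and $\operatorname{tr}(WZ^2)>0$. This shows that $\Gamma\succ0$ and $M\succ0$.

We treat rows and columns of $T$ together through the symmetric matrices
$$
\mathbf T=\begin{pmatrix}0&T\\T^\top&0\end{pmatrix},\qquad\mathbf Z=(I_d\otimes Z)\oplus Z,\qquad\mathbf E=(E\otimes I_n)\oplus0,
$$
$$
\mathbf X=\mathbf E-\mathbf Z,\qquad\mathbf J=\mathbf X\mathbf T+\mathbf T\mathbf X .
$$
Since $\mathbf T^{2q}=(TB^{q-1}T^\top)\oplus B^q$, for $k=1,2$ we have
$$
\operatorname{tr}(\mathbf T^{2q}\mathbf E^k)=\operatorname{tr}(GE^k),\qquad\operatorname{tr}(\mathbf T^{2q}\mathbf Z^k)=\operatorname{tr}(\Omega Z^k). \tag{7}
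$$

**Evolution along a geodesic.** Replacing $S^{-1/2}$ and $Q^{1/2}$ by other factors of $V$ and $Q$ only conjugates these matrices by orthogonal matrices. At $\gamma(t)$ we use the factors $S^{-1/2}P_t^{1/2}$ and $Q^{1/2}e^{tE/2}$, where $P_t=(I+tZ)^{-1}$. Then $E$ is constant, and
$$
T(t)=(e^{tE/2}\otimes P_t^{1/2})\,T\,P_t^{1/2},\qquad Z(t)=ZP_t .
$$
Differentiating in $t$ gives
$$
\dot{\mathbf T}=\tfrac12\mathbf J,\qquad\dot{\mathbf X}=\mathbf Z^2,\qquad\dot{\mathbf Z}=-\mathbf Z^2. \tag{8}
$$
Finally,
$$
g(\gamma(t))=\frac1{2q}\operatorname{tr}\mathbf T(t)^{2q}-t\operatorname{tr}E-\log\det Q. \tag{9}
$$

## B Important lemmas

For symmetric $Y$, let $[Y]=(\operatorname{tr}\mathbf T^{2q}Y^2)^{1/2}$ and $\langle\!\langle Y\rangle\!\rangle=\max\{\|Y\|,[Y]\}$. Both satisfy the triangle inequality.

**Lemma 3 (Weighted traces).** *Let $\mathbf T$ be any symmetric matrix, and let $Y,Y_1,Y_2,Y_3$ be symmetric.*

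*(a) For $0\le k\le q$, $\ \|\mathbf T^{q-k}Y\mathbf T^k\|_F\le[Y]$.*

*(b) For nonnegative integers with $k+l+m=2q$,*
$$
|\operatorname{tr}(\mathbf T^mY_1\mathbf T^kY_2\mathbf T^lY_3)|\le\langle\!\langle Y_1\rangle\!\rangle\langle\!\langle Y_2\rangle\!\rangle\langle\!\langle Y_3\rangle\!\rangle .
$$

*Proof.* (a) Work in an eigenbasis of $\mathbf T$, with eigenvalues $\tau_i$. The squared norm is $\sum_{i,j}\tau_i^{2(q-k)}\tau_j^{2k}Y_{ij}^2$. By the weighted AM–GM inequality,
$$
\tau_i^{2(q-k)}\tau_j^{2k}\le\tfrac{q-k}q\tau_i^{2q}+\tfrac kq\tau_j^{2q}.
$$
Summing and using $Y_{ij}=Y_{ji}$ gives $[Y]^2$.

(b) By cyclicity we may assume $m\ge k,l$. Then $k,l\le q$ and $m=(q-k)+(q-l)$. The trace equals
$$
\operatorname{tr}\big((\mathbf T^{q-k}Y_1\mathbf T^k)\,Y_2\,(\mathbf T^lY_3\mathbf T^{q-l})\big),
$$
whose absolute value is at most $[Y_1]\,\|Y_2\|\,[Y_3]$ by (a). ∎

We call a trace as in (b) a *word* in $Y_1,Y_2,Y_3$. The *mass* of a linear combination is the sum of the absolute values of its coefficients.

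**Lemma 4 (First two derivatives).** *Put $b_k=\|\mathbf T^{q-1-k}\mathbf J\mathbf T^k\|_F$ and $\Xi=\frac12\sum_{k=0}^{q-1}b_k^2$. At every point of $\mathcal M$,*
$$
\mathrm Dg[v]=\operatorname{tr}((G-I)E)-\operatorname{tr}(\Omega Z),\qquad\mathrm D^2g[v]=\Xi+\|h\|_M^2, \tag{10}
$$
$$
\tfrac13\operatorname{tr}(GE^2)\le\mathrm D^2g[v]\le4q\operatorname{tr}(GE^2)+5q\|h\|_M^2. \tag{11}
$$

*Proof.* By (8) and (9), $\frac d{dt}g(\gamma(t))=\operatorname{tr}(\mathbf T^{2q}\mathbf X)-\operatorname{tr}E$. With (7), this gives the first formula. Differentiating again,
$$
\mathrm D^2g[v]=\frac12\sum_{k+l=2q-1}\operatorname{tr}(\mathbf T^k\mathbf J\mathbf T^l\mathbf X)+\operatorname{tr}(\mathbf T^{2q}\mathbf Z^2).
$$
For $i+j=q-1$, pair the terms $(k,l)=(2i,2j+1)$ and $(2i+1,2j)$. Their sum is
$$
\operatorname{tr}\big(\mathbf T^{2i}\mathbf J\mathbf T^{2j}(\mathbf T\mathbf X+\mathbf X\mathbf T)\big)=\operatorname{tr}(\mathbf T^{2i}\mathbf J\mathbf T^{2j}\mathbf J)=b_j^2 .
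$$
This proves (10).

For the upper bound in (11), Lemma 3(a) gives $b_k\le2[\mathbf X]$. Hence, by (7),
$$
\Xi\le2q[\mathbf X]^2\le4q\big(\operatorname{tr}(GE^2)+\|h\|_M^2\big).
$$

For the lower bound, the upper right block of $\mathbf J$ is
$$
J=(E\otimes I)T-(I\otimes Z)T-TZ .
$$
Since $b_0=b_{q-1}$, we have $\Xi\ge b_{q-1}^2\ge\|JB^{(q-1)/2}\|_F^2$. Multiply each of the three terms of $J$ on the right by $B^{(q-1)/2}$. Their squared Frobenius norms are
$$
\operatorname{tr}(GE^2),\qquad\operatorname{tr}(W'Z^2),\qquad\operatorname{tr}(BZB^{q-1}Z).
$$
The last is at most $\operatorname{tr}(WZ^2)$, by Lemma 3(a) with $B^{1/2}$ in place of $\mathbf T$. The triangle inequality now gives
$$
\operatorname{tr}(GE^2)^{1/2}\le\Xi^{1/2}+\operatorname{tr}(W'Z^2)^{1/2}+\operatorname{tr}(WZ^2)^{1/2}\le(3\,\mathrm D^2g[v])^{1/2}.\qquad∎
$$

**Lemma 5 (Inscribed ellipsoids).** *If $G\preceq2I$, then $\|Z\|^2\le2|a|^2$. If $z$ is balanced, then*
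$$
\|Z\|\le4\|h\|_M,\qquad\operatorname{tr}\Omega\le4d,\qquad\|\nabla_xg\|_{M^{-1}}\le\sqrt{\operatorname{tr}\Omega}.
$$

*Proof.* If $G\preceq2I$, then $\operatorname{tr}B^q=\operatorname{tr}G\le2d\le2^q$. So $\|B\|\le2$, and (6) gives the first claim. It also follows that $\operatorname{tr}\Omega=2\operatorname{tr}G\le4d$.

Now let $z$ be balanced. In an eigenbasis of $B$, split the eigenvalues at $\frac12$ and apply (6) to the small ones:
$$
\tfrac12|a|^2\le a^\top Ga=\operatorname{tr}(B^{q-1}Z^2)\le2\operatorname{tr}(B^qZ^2)+n2^{-q}|a|^2\le2\|h\|_M^2+\tfrac14|a|^2 .
$$
Hence $|a|^2\le8\|h\|_M^2$ and $\|Z\|\le4\|h\|_M$. Finally, $|\langle\nabla_xg,h\rangle|=|\operatorname{tr}(\Omega Z)|\le\sqrt{\operatorname{tr}\Omega}\,\|h\|_M$ by Cauchy–Schwarz. ∎

## C Proofs for the barrier

### C.1 Proof of Proposition 1

The matrix $\Gamma_0=[\operatorname{tr}(A_iVA_jV)]_{ij}$ is positive definite. We have $\operatorname{tr}B=\operatorname{tr}(\Gamma_0Q)$ and $\operatorname{tr}B^q\ge n^{1-q}(\operatorname{tr}B)^q$. Thus $g(x,Q)\to\infty$ when $Q$ becomes unbounded or approaches a singular matrix, and a minimizer exists.

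By (11) and $G\succ0$, the Hessian $\mathcal H_Qg$ is positive definite everywhere. So the minimizer is the unique critical point. By (10), it is characterized by $G=I$. There $\operatorname{tr}B^q=d$, which gives the formula for $F$. The implicit function theorem, applied to the equation that the gradient in $Q$ vanishes, gives smoothness and the formula for $\mathrm DQ^*$, as in [1].

Let $H=\mathrm DQ^*(x)[h]$. The curves $\mathrm{Exp}_{Q^*(x)}(tH)$ and $Q^*(x+th)$ differ by $O(t^2)$. The second is a critical point of $g(x+th,\cdot)$ for every $t$. Hence
$$
g(\gamma(t))-F(x+th)=O(t^4).
$$
Both terms are smooth in $t$, so (4) follows. The case $k=1$ gives $\nabla F=\nabla_xg$. ∎

### C.2 Proof of Lemma 1

Geodesic convexity follows from (10), and claim 1 follows from Lemma 5.

*Claim 2.* By (10) and (11), $\|h\|_M^2\le\mathrm D^2g[v]$ and $\|E\|_F^2\le2\operatorname{tr}(GE^2)\le6\,\mathrm D^2g[v]$. This gives the lower bound. The upper bound follows from (11) and $G\preceq2I$.

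For the remaining claims, Lemma 5 and (7) give $\langle\!\langle\mathbf Z\rangle\!\rangle\le4\|h\|_M$ and $\langle\!\langle\mathbf E\rangle\!\rangle\le\sqrt2\|E\|_F$. Therefore
$$
\langle\!\langle\mathbf X\rangle\!\rangle\le5\|v\|_z,\qquad\langle\!\langle\mathbf Z\rangle\!\rangle\le5\|v\|_z. \tag{12}
$$

*Claim 3.* Differentiating (9) three times gives $\mathrm D^3g[v]=I_1+I_2+I_3$, where
$$
I_1=\frac14\sum_{k+l+m=2q-3}\operatorname{tr}(\mathbf T^m\mathbf J\mathbf T^k\mathbf J\mathbf T^l\mathbf J),
$$
$$
I_2=3\sum_{k+l=2q-2}\operatorname{tr}(\mathbf T^k\dot{\mathbf T}\mathbf T^l\ddot{\mathbf T}),\qquad I_3=\operatorname{tr}(\mathbf T^{2q-1}\dddot{\mathbf T}).
$$

By (8), the derivative of each of $\mathbf T,\mathbf X,\mathbf Z$ is a combination of monomials of mass one. So $\dot{\mathbf T}$, $\ddot{\mathbf T}$, $\dddot{\mathbf T}$ are combinations of mass at most $1$, $2$, $6$. Each monomial in the $j$-th derivative contains one factor $\mathbf T$ and $j$ factors from $\{\mathbf X,\mathbf Z\}$. Thus $I_2+I_3$ is a combination of words in $\mathbf X$ and $\mathbf Z$ of mass at most $6(2q-1)+6=12q$. Lemma 3(b) and (12) give
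$$
|I_2+I_3|\le1500\,q\,\|v\|_z^3 .
$$

The sum $I_1$ has order $q^2$ terms and needs a finer estimate. By cyclicity, the sum of their absolute values is at most three times the sum over triples with $m\ge k,l$. Such triples have $k,l\le q-2$. Expand the middle factor $\mathbf J$ as $\mathbf X\mathbf T+\mathbf T\mathbf X$. The first resulting term is
$$
\operatorname{tr}\big((\mathbf T^{q-1-k}\mathbf J\mathbf T^k)\,\mathbf X\,(\mathbf T^{l+1}\mathbf J\mathbf T^{q-2-l})\big),
$$
whose absolute value is at most $\|\mathbf X\|\,b_kb_{l+1}$. Likewise, the second is bounded by $\|\mathbf X\|\,b_{k+1}b_l$. Therefore
$$
|I_1|\le\frac32\|\mathbf X\|\Big(\sum_{k=0}^{q-1}b_k\Big)^2\le3q\|\mathbf X\|\,\Xi\le15\,q\,\|v\|_z\,\mathrm D^2g[v].
$$
Claim 2 gives $\|v\|_z^2\le7\,\mathrm D^2g[v]$. Since $15\sqrt7+1500\cdot7^{3/2}<3\cdot10^4$, claim 3 follows.

*Claim 4.* Let $\bar Z$ and $\bar{\mathbf Z}$ be the matrices associated with $\bar h$. Along $\gamma$ we have $\bar Z(t)=P_t^{1/2}\bar ZP_t^{1/2}$. The derivative of $\bar{\mathbf Z}(t)$ at $0$ is therefore $-\frac12(\mathbf Z\bar{\mathbf Z}+\bar{\mathbf Z}\mathbf Z)$. By (7),
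$$
\|\bar h\|^2_{M(\gamma(t))}=\operatorname{tr}\big(\mathbf T(t)^{2q}\bar{\mathbf Z}(t)^2\big).
$$
Its derivative at $0$ is a combination of words of mass at most $2q+2$. Each word contains $\bar{\mathbf Z}$ twice and one of $\mathbf X,\mathbf Z$ once. By Lemma 3(b), the derivative is at most $(2q+2)\cdot5\|v\|_z\cdot16\|\bar h\|_M^2$ in absolute value. Since $q\ge4$, this proves the claim. ∎

### C.3 Proof of Theorem 1

At $z=(x,Q^*(x))$ we have $G=I$, so $z$ is balanced and $\operatorname{tr}\Omega=2d$. Consider derivatives of $F$ in a direction $h$. By (4), (10) and Lemma 5,
$$
F''\ge\|h\|_M^2,\qquad(F')^2\le2d\,\|h\|_M^2\le2d\,F''.
$$
By (4) and claim 3 of Lemma 1, $|F'''|\le2\sqrt\kappa\,(F'')^{3/2}$. Hence $\kappa F$ is convex and satisfies both inequalities of Definition 1 with $\nu=2\kappa d$.

It remains to check the behavior at the boundary. By Lemma 5, the ellipsoid
$$
\{x+h:\ h^\top Q^*(x)^{-1}h<\tfrac12\}
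$$
lies in $K$. It is symmetric about $x$, so it also lies in a slab of width $2\operatorname{dist}(x,\partial K)$. Since $K$ is bounded, its volume tends to zero as $x\to\partial K$. Thus $F(x)=d/q-\log\det Q^*(x)\to\infty$. ∎

## D Proofs for the algorithm

### D.1 Proof of Lemma 2

For a frozen step, we restrict all vectors and Hessians to the factor $\mathbb S^d_{++}$.

*Hessian bounds.* At any point with $\frac12I\preceq I+\Delta\preceq2I$,
$$
\tfrac17\|v\|_z^2\le\mathrm D^2\Psi[v]\le8q\|v\|_z^2. \tag{13}
$$
For a joint step, $I+\Delta=G$, and this is claim 2 of Lemma 1. For a frozen step, $\mathrm D^2\Psi[v]=\mathrm D^2g[v]+s\operatorname{tr}(QE^2)$. By (11), this lies between $\frac13\operatorname{tr}((I+\Delta)E^2)$ and $4q\operatorname{tr}((I+\Delta)E^2)$, which gives (13).

*The step.* Let $\xi$ be the gradient of $\Psi$ at $z$ for the norm $\|\cdot\|_z$, so that $\|\xi\|_z=r$. The update (5) replaces $Q$ by $Q^{1/2}(I-\eta\Delta)Q^{1/2}$. It therefore follows the geodesic $\gamma$ with $E=\log(I-\eta\Delta)$ up to time $1$. Since $|\log(1-y)+y|\le y^2$ for $|y|\le\frac12$, the velocity satisfies
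$$
v=-\eta\xi+e,\qquad\|e\|_z\le\eta^2r^2,\qquad\|v\|_z\le2\eta r .
$$
For a joint step, $\|Z\|\le8\eta r<1$ by Lemma 5. So $\gamma([0,1])\subset\mathcal M$.

*Estimates along the step.* Let $[0,t_*]\subseteq[0,1]$ be the maximal interval on which $\frac12I\preceq I+\Delta\preceq2I$ and, for a joint step, $\frac12M(z)\preceq M(\gamma(t))\preceq2M(z)$. Parallel transport is the identity on the first factor of $\mathcal M$ and an isometry on the second. So on this interval the speed of $\gamma$ is at most $2\sqrt2\,\eta r$. For a joint step, claim 4 of Lemma 1 then gives
$$
e^{-36r}M(z)\preceq M(\gamma(t))\preceq e^{36r}M(z). \tag{14}
$$

Transport the differential and the Hessian of $\Psi$ from $\gamma(t)$ back to $z$. Represent them, using $\|\cdot\|_z$, by a vector $\xi(t)$ and a self-adjoint operator $\mathcal H(t)$. By (13), the spectrum of $\mathcal H(t)$ lies in $[\frac1{14},16q]=[\frac1{14},\frac1\eta]$. Moreover,
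$$
\xi(t)=\xi+\int_0^t\mathcal H(t')\,v\,dt' .
$$
Hence $\|\Delta(\gamma(t))\|_F\le\|\xi(t)\|_z\le3r$. This bound and (14) show that the inequalities defining $t_*$ are strict at $t_*$. By continuity, $t_*=1$.

*Contraction.* Let $\bar{\mathcal H}=\int_0^1\mathcal H(t)\,dt$. Then $\xi(1)=(I-\eta\bar{\mathcal H})\xi+\bar{\mathcal H}e$, so
$$
\|\xi(1)\|_z\le(1-\eta/14+\eta r)\,r .
$$
By (14), passing to the norm at $\gamma(1)$ costs a factor of at most $e^{18r}$. Since $r\le\eta/600$, the new residual is at most
$$
e^{19r-\eta/14}\,r\le(1-\eta/28)\,r.\qquad∎
$$

### D.2 Proof of Theorem 2

**Invariant.** We show that the residual is at most $r_0/2$ initially and after every step.

At $x_0$, Assumption 2 gives $\|S^{-1/2}A_iS^{-1/2}\|\le1/\rho$. With $Q=\lambda I$, we get $\|B\|\le\lambda d/\rho^2=r_0/(2n)$. Since $sQ=I$, the initial residual is $\|G\|_F\le\operatorname{tr}B^q\le r_0/2$.

Each change of $(u,s)$ increases the residual by at most $3\delta\sqrt d$:

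- In line 2, the increase is at most $\delta\|sQ\|_F\le2\delta\sqrt d$, because $sQ\preceq I+\Delta\preceq2I$.
- In line 3, the $x$-component of the residual is zero, and $\Delta$ changes by at most $\delta$.
- In lines 4 and 6, the increase is at most $\delta\|u\|_{M^{-1}}\le\delta(r_0+2\sqrt d)$, by Lemma 5.
- In line 5, it is at most $2\delta$.

By the choice of $\delta$, we have $3\delta\sqrt d\le\eta r_0/56$. So Lemma 2 applies, and after the step the residual is at most
$$
(1-\eta/28)(1+\eta/28)\,r_0/2\le r_0/2 .
$$

**Length of line 2.** Here $G\preceq I+\Delta\preceq2I$. By Lemma 5, the ellipsoid $\{x_0+h:h^\top Q^{-1}h<\frac12\}$ lies in $K$, so $\|Q\|\le2R^2$. The loop stops at the latest when $s\le\delta/(2\sqrt dR^2)$. This takes $O(\delta^{-1}\log(nR/\rho))$ steps.

**Length of line 4.** At a balanced point, claim 1 of Lemma 1 implies
$$
\|w\|_{M^{-1}}\le2\,\mathrm{osc}(w)\qquad\text{for all }w\in\mathbb R^d. \tag{15}
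$$
Let $u_0$ be the vector chosen in line 3. At $x_0$, every $h$ with $|h|\le\rho$ has $\|Z\|\le1$. So $|\langle u_0,h\rangle|=|\operatorname{tr}(\Omega Z)|\le4d$, and hence $\mathrm{osc}(u_0)\le8dR/\rho$. By (15), after $k$ passes through the loop,
$$
\|u\|_{M^{-1}}\le16d(R/\rho)(1-\delta)^k .
$$
The loop therefore stops after $O(\delta^{-1}\log(nR/\rho))$ steps.

**Accuracy.** From line 5 onward, $u=\tau c$ for some $\tau>0$. By (15), $\tau\ge\delta/(2\,\mathrm{osc}(c))$ at line 5. Line 6 multiplies $\tau$ by at least $10d/(\delta\epsilon)$. So at the end,
$$
\tau\ge\frac{5d}{\epsilon\,\mathrm{osc}(c)} .
$$

Let $(x,Q)$ be the final point and let $y\in K$. Put $h=y-x$, $N=\|h\|_M$, $Y=I+Z\succeq0$ and $m=\operatorname{tr}(\Omega Y)\ge0$. By Lemma 5,
$$
Z^2\preceq Y^2+I\preceq(1+4N)Y+I .
$$
Taking the trace against $\Omega$ gives $N^2\le(1+4N)m+4d$. Consequently,
$$
N\le4m+\sqrt{m+4d}\le5m+1+2\sqrt d .
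$$
Using the invariant, $\langle\nabla_xg,h\rangle=\operatorname{tr}\Omega-m$ and $r_0\le\frac15$, we obtain
$$
\tau\langle c,x-y\rangle=-\langle u+\nabla_xg,h\rangle+\langle\nabla_xg,h\rangle\le r_0N+4d-m\le5d .
$$
Thus $\langle c,x-y\rangle\le\epsilon\,\mathrm{osc}(c)$ for every $y\in K$.

Finally, line 6 takes $O(\delta^{-1}\log(n/\epsilon))$ steps and $\delta^{-1}=O(\sqrt d\log^2n)$. Adding the lengths of the three loops proves the theorem. ∎

### D.3 Proof of Corollary 1

After line 2, setting $s=0$ leaves a residual of at most $r_0/2+\delta\le r_0$. By Lemma 2, each further frozen step multiplies the residual $r$ by at most $1-\eta/28$ and has length at most $2\eta r$. The iterates therefore converge to a critical point, which is $Q^*(x_0)$. An iterate with residual $r$ is within distance $2\eta r\cdot28/\eta=56r$ of this limit. Hence $O(q\log(1/\epsilon))$ steps suffice. The bound on $F$ follows from Proposition 1, because $\log\det$ is $\sqrt d$-Lipschitz for the affine-invariant metric. ∎
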